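\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremIntro}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\lto}{\mathord{<}}
\newcommand{\restricted}{\mathord{\restriction}}
\newcommand{\Pset}{\mathcal{P}}
\newcommand{\setof}[2]{\{ #1 \mid #2 \}}
\newcommand{\ordof}[2]{\langle #1 \mid #2 \rangle}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\ot}{ot}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Ult}{Ult}

\title{An equiconsistency for HOD at the level of supercompactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Suppose countable sequences of ordinals are ordinal definable, successors of
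inaccessible cardinals are inaccessible in $\HOD$, and there is a measurable
cardinal. This theory is shown to be equiconsistent with the existence of a
$\lto\lambda$-supercompact cardinal below an inaccessible $\lambda$.
The lower bound needs no iterability hypothesis and no assumption on how the
model was obtained.
\end{abstract}
\maketitle

\section{Introduction}

Gitik and Merimovich \cite{GM} call $\kappa$ \emph{$\lto\lambda$-supercompact}
when a single elementary embedding $j\colon V\to M$, with $M$ transitive, satisfies
$\crit j=\kappa$, $j(\kappa)\geq\lambda$, and ${}^{<\lambda}M\subseteq M$.
Their first result contains the following:

\begin{theorem*}
Let $\kappa$ be $\lto\lambda$-supercompact, where $\lambda>\kappa$ is
inaccessible. In some generic extension $\cf\kappa=\omega$, $\kappa^+=\lambda$,
and $(\kappa^+)^{\HOD_{\{x\}}}<\kappa^+$ for all $x\subseteq\kappa$.
\end{theorem*}

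From a stronger assumption of the same kind they go on to make every uncountable
regular cardinal measurable in $\HOD$, and they remark that measurable cardinals
can be retained. The earlier global failures of weak covering for $\HOD$, due to
Dobrinen--Friedman \cite{DF} and Cummings--Friedman--Golshani \cite{CFG}, also
start at or beyond supercompactness.

Is supercompactness needed for results of this type, or only for their proofs?
Blue, Larson and Sargsyan \cite{BLS} recently made every uncountable regular
cardinal $\omega$-strongly measurable in $\HOD$ from less than a Woodin limit of
Woodin cardinals. So the failure of weak covering does not by itself need
supercompactness. We show that in the presence of a measurable cardinal and of
definable countable sequences it does, and that the assumption of the above
theorem is then exactly the right one.

Say that $\HOD$ is \emph{$\omega$-correct} if each ordinal of cofinality $\omega$
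has cofinality $\omega$ in $\HOD$.

\begin{theoremIntro}\label{Equi}
The following are equiconsistent over ZFC.
\begin{enumerate}
\item There are $\kappa<\lambda$ such that $\lambda$ is inaccessible and $\kappa$
is $\lto\lambda$-supercompact.
\item There is a measurable cardinal, every countable sequence of ordinals is in
$\HOD$, and for every inaccessible $\alpha$ and every $x\subseteq\alpha$ the
cardinal $\alpha^+$ is inaccessible in $\HOD_{\{x\}}$.
\item $\HOD$ is $\omega$-correct, and some normal measure concentrates on the
cardinals $\alpha$ such that $\alpha^+$ is inaccessible in $\HOD$.
\end{enumerate}
\end{theoremIntro}

There is a similar equiconsistency with ``measurable in $\HOD$'' in place of
``inaccessible in $\HOD$'' in (3), see Corollary~\ref{Scheme}.

The lower bounds near this level that we know of are of two kinds.
Neeman and Steel \cite{NS} reach subcompact cardinals under an iteration
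hypothesis. Apter--Hamkins \cite{AH} and Viale--Wei\ss{} \cite{VW} reach
supercompact cardinals, assuming the universe is a forcing extension of a
prescribed form. We use neither kind of assumption. The lower bound in
Theorem~\ref{Equi} comes from the following dichotomy, which does not assume
$\omega$-correctness. Here $S^\rho_\omega=\setof{\xi<\rho}{\cf\xi=\omega}$.

\begin{theoremIntro}\label{Dichotomy}
Let $U$ be a normal measure on $\kappa$, and suppose $\alpha^+$ is inaccessible in
$\HOD$ for $U$-almost all $\alpha$. Put $\lambda=\kappa^+$. Then at least one of the
following holds.
\begin{enumerate}
\item In some inner model, $\lambda$ is inaccessible and $\kappa$ is
$\lto\lambda$-supercompact.
\item For $U$-almost all $\alpha$ there is $\mu<\alpha^+$ such that for no
$\rho<\alpha^+$ of uncountable cofinality does $\HOD$ contain a $\mu$-sequence of
pairwise disjoint stationary subsets of $S^\rho_\omega$.
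\end{enumerate}
\end{theoremIntro}

If one only wants a model with a supercompact cardinal, the measurable cardinal
can be weakened to one compatible with $V=L$.

\begin{theoremIntro}\label{Subtle}
Suppose $\kappa$ is subtle, $\HOD$ is $\omega$-correct, and $\alpha^+$ is
inaccessible in $\HOD$ for every inaccessible $\alpha<\kappa$. Then for unboundedly
many $\alpha<\kappa$, $V_{\alpha^+}\cap\HOD$ is a model of ZFC in which $\alpha$ is
supercompact.
\end{theoremIntro}

We fall short of the question left open in \cite{GM}, whether all uncountable
regular cardinals can be measurable in $\HOD$ while there is a supercompact
cardinal. By the dichotomy theorems of Woodin \cite{W} and Goldberg \cite{G}, such a
model would refute the $\HOD$ conjecture for a supercompact cardinal.
We also do not know whether $\omega$-correctness can be dropped from
Theorem~\ref{Equi}(3). It is a real restriction: it makes $\HOD$ compute
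successors of singular cardinals (Corollary~\ref{Singulars}), so it fails in the
global model of \cite{GM}.

Several ideas are borrowed. Reading the range of an embedding off a stationary
partition is due to Solovay \cite{So}, and its use for $\HOD$ is due to Woodin
\cite{W}; see also \cite{G}. That a failure of weak covering on a set of measure
one puts pieces of the embedding into the ultrapower is the idea of Steel's
covering theorem for $K^c$ \cite{St}. Partial master conditions come from Magidor
\cite{M}. What makes these fit together is that the $\HOD$s of the first and the
second ultrapowers agree far enough, even when neither agrees with $\HOD$.
A condensation argument then makes the lower bound exact.

Section~\ref{sec:Tools} collects the tools. Theorems~\ref{Dichotomy}
and~\ref{Subtle} are proved in Section~\ref{sec:Lower}, and Theorem~\ref{Equi} is
completed in Section~\ref{sec:Upper}. The reader should be familiar with
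supercompactness measures and with backward Easton iterations, as in \cite{C}.

\section{HOD tools}\label{sec:Tools}

Successors, cofinalities and stationarity are computed in $V$ unless another model
is named. For a set of ordinals $x$, $\HOD_{\{x\}}$ is the class of sets
hereditarily definable from ordinals and $x$.

We begin with a form of Solovay's splitting theorem. The ordinal $\rho$ in it need
not be a cardinal of $V$.

\begin{claim}\label{Split}
Suppose $\HOD$ is $\omega$-correct and $\rho>\omega$ is regular in $\HOD$. Then
$\cf\rho>\omega$, and $\HOD$ contains a $\rho$-sequence of pairwise disjoint
stationary subsets of $S^\rho_\omega$.
\end{claim}
\begin{proof}
That $\cf\rho>\omega$ is immediate from $\omega$-correctness. For
$\gamma\in S^\rho_\omega$ let $c_\gamma$ be the least increasing cofinal
$\omega$-sequence in $\gamma$, in the canonical well-order of $\HOD$.

There is $n<\omega$ such that $\setof{\gamma\in S^\rho_\omega}{c_\gamma(n)\geq\eta}$
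is stationary for each $\eta<\rho$. Otherwise, for each $n$ choose $\eta_n<\rho$
and a club $C_n$ such that $c_\gamma(n)<\eta_n$ on $C_n\cap S^\rho_\omega$. Any
$\gamma\in S^\rho_\omega\cap\bigcap_n C_n$ above $\sup_n\eta_n$ gives a
contradiction. Fix the least such $n$.

A regressive function on a stationary subset of $\rho$ is bounded on a stationary
set. To see this, apply Fodor's lemma along a club of order type $\cf\rho$.
Hence for each $\eta<\rho$ there is a least $\eta'<\rho$ such that
\[
 \setof{\gamma\in S^\rho_\omega}{\eta\leq c_\gamma(n)<\eta'}
\]
is stationary. Put $\eta_0=0$ and $\eta_{\iota+1}=\eta_\iota'$, and take suprema at
limits. This recursion is ordinal definable and $\rho$ is regular in $\HOD$, so
$\eta_\iota<\rho$ for all $\iota<\rho$. The sets
$\setof{\gamma\in S^\rho_\omega}{\eta_\iota\leq c_\gamma(n)<\eta_{\iota+1}}$, for
$\iota<\rho$, are as required.
\end{proof}

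\begin{corollary}\label{Singulars}
If $\HOD$ is $\omega$-correct, then $(\nu^+)^{\HOD}=\nu^+$ for every singular
cardinal $\nu$.
\end{corollary}
\begin{proof}
Let $\rho=(\nu^+)^{\HOD}$. A club of order type $\cf\rho$ meets each of the $\rho$
disjoint sets of Claim~\ref{Split}. So $|\rho|=\cf\rho$ is regular, and
$|\rho|\neq\nu$.
\end{proof}

The next claim is Solovay's.

\begin{claim}\label{Range}
Let $\pi\colon P\to Q$ be an elementary embedding between transitive models of ZFC.
Let $\rho\in P$ have uncountable cofinality, and assume $\pi(\xi)=\sup\pi''\xi$ for
all $\xi\in S^\rho_\omega$. Let $\vec S=\ordof{S_\iota}{\iota<\mu}\in P$ consist of
pairwise disjoint stationary subsets of $S^\rho_\omega$. Write
$\pi(\vec S)=\ordof{T_\iota}{\iota<\pi(\mu)}$ and $\gamma=\sup\pi''\rho$. Then
\[
 \pi''\mu=\setof{\iota<\pi(\mu)}{T_\iota\cap S^\gamma_\omega
 \text{ is stationary in }\gamma}.
\]
\end{claim}
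\begin{proof}
Note that $\cf\gamma=\cf\rho$. Let $\iota<\mu$ and let $C\subseteq\gamma$ be a club.
The limit ordinals $\xi<\rho$ with $\sup\pi''\xi\in C$ form a club, so one of them
is in $S_\iota$. For this $\xi$ we have
$\pi(\xi)\in C\cap T_{\pi(\iota)}\cap S^\gamma_\omega$.

Conversely, suppose $T_\iota\cap S^\gamma_\omega$ is stationary. It then contains
$\sup\pi''\xi$ for some limit $\xi<\rho$. Necessarily $\cf\xi=\omega$, so
$\pi(\xi)\in T_\iota$. By elementarity $\xi\in S_{\bar\iota}$ for some
$\bar\iota<\mu$. Since the $T$'s are pairwise disjoint, $\iota=\pi(\bar\iota)$.
\end{proof}

\begin{definition}
A \emph{$(\kappa,\lambda)$-tower} is a sequence $\ordof{U_\rho}{\kappa\leq\rho<\lambda}$
such that $U_\rho$ is a normal fine $\kappa$-complete ultrafilter on
$\Pset_\kappa(\rho)$, and for $\rho<\rho'$ the map $\sigma\mapsto\sigma\cap\rho$
projects $U_{\rho'}$ to $U_\rho$.
\end{definition}

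\begin{claim}\label{Derived}
Let $\pi\colon P\to Q$ be an elementary embedding between transitive models of ZFC,
with critical point $\kappa$, and suppose $P$ is a rank initial segment of $Q$.
Let $\kappa<\nu\leq\pi(\kappa)$, where $\nu$ is either a strong limit cardinal of $P$
or the height of $P$. Assume $\pi''\rho\in Q$ for all $\rho<\nu$. For
$\kappa\leq\rho<\nu$ set
\[
 U_\rho=\setof{X\in\Pset(\Pset_\kappa(\rho))^P}{\pi''\rho\in\pi(X)}.
\]
Then $U_\rho\in P$. In $P$ it is a normal fine $\kappa$-complete ultrafilter on
$\Pset_\kappa(\rho)$, and it is the projection of $U_{\rho'}$ whenever
$\rho<\rho'<\nu$.
\end{claim}
\begin{proof}
The set $\pi''\rho$ is in $Q$ and has order type $\rho<\pi(\kappa)$, so it belongs
to $\pi(\Pset_\kappa(\rho)^P)$. Choose $\mu<\nu$ and a surjection
$e\colon\mu\to\Pset(\Pset_\kappa(\rho))^P$ in $P$. The function $\pi\restricted\mu$
enumerates $\pi''\mu$, so it is in $Q$. So are $e$ and $\pi(e)$. Therefore
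\[
 U_\rho=\setof{e(\iota)}{\iota<\mu,\ \pi''\rho\in\pi(e)(\pi(\iota))}\in Q.
\]
Its rank is below the height of $P$, hence $U_\rho\in P$.

It is a $\kappa$-complete ultrafilter in $P$ since $\crit\pi=\kappa$. It is fine and
normal since the members of $\pi''\rho$ are exactly the $\pi(\xi)$ with $\xi<\rho$.
The projection property follows from $\pi''\rho'\cap\pi(\rho)=\pi''\rho$.
\end{proof}

We also need the usual passage from a tower to an embedding.

\begin{claim}\label{Tower}
Let $\lambda>\kappa$ be inaccessible, let $\vec U$ be a $(\kappa,\lambda)$-tower, and
let $i\colon V\to M$ be the direct limit of its ultrapowers.
\begin{enumerate}
\item The embedding $i$ witnesses that $\kappa$ is $\lto\lambda$-supercompact, and
$X\in U_\rho$ iff $i''\rho\in i(X)$, for $X\subseteq\Pset_\kappa(\rho)$.
\item For $f\colon\kappa\to\kappa$, the value $i(f)(\kappa)$ depends only on
$V_\lambda$ and $\vec U$.
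\item Suppose $\pi$ is an elementary embedding between transitive models of ZFC,
possibly lying in a larger universe. Suppose $V_\lambda$ is a rank initial segment
of its domain, $\crit\pi=\kappa$, and $X\in U_\rho$ iff $\pi''\rho\in\pi(X)$.
If $\pi(f)(\kappa)=\lambda$, then $i(f)(\kappa)=\lambda$.
\end{enumerate}
\end{claim}
\begin{proof}
The limit is well-founded because $\cf\lambda>\omega$. Let
$k_\rho\colon\Ult(V,U_\rho)\to M$ be the limit map. An ordinal $\xi\leq\rho$ is
represented by $\sigma\mapsto\ot(\sigma\cap\xi)$ in all ultrapowers from the
$\rho$-th on. So $k_\rho$ fixes all $\xi\leq\rho$, and it maps the class of the
identity function to $i''\rho$. Also $i(\kappa)>\rho$ for all $\rho<\lambda$.
Given $\mu<\lambda$ and a $\mu$-sequence from $M$, choose $\rho\geq\mu$ so that all
its terms are in the range of $k_\rho$. The sequence of preimages is in
$\Ult(V,U_\rho)$, and $k_\rho$ maps it to the given sequence. This proves (1).

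The ordinals below $i(\kappa)$ are the $i(g)(i''\rho)$ with
$g\colon\Pset_\kappa(\rho)\to\kappa$. These functions are in $V_\lambda$, and
$\vec U$ determines the order between them. This proves (2).

For (3), $i(g)(i''\rho)\mapsto\pi(g)(\pi''\rho)$ is a well-defined order preserving
map from $i(\kappa)$ to the ordinals. It fixes each $\xi<\lambda$ and sends
$i(f)(\kappa)$ to $\lambda$. Hence $i(f)(\kappa)=\lambda$.
\end{proof}

\section{The lower bounds}\label{sec:Lower}

We first prove Theorem~\ref{Dichotomy}. Let $\kappa$, $U$ and $\lambda=\kappa^+$ be
as in its statement, and assume that alternative (2) fails.

Let $j\colon V\to M_1$ be the ultrapower by $U$, and let $M_2=\Ult(M_1,j(U))$. Then
$j\restricted M_1\colon M_1\to M_2$ is elementary. This map has critical point
$\kappa$; it is not the ultrapower map of $j(U)$. Both $M_1$ and $M_2$ are closed
under $\kappa$-sequences in $V$. In particular $(\kappa^+)^{M_1}=\lambda$.

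If $\omega<\cf\gamma\leq\kappa$, then every club of $\gamma$ contains a club of size
at most $\kappa$, which lies in $M_1$ and in $M_2$. So for such $\gamma$ both models
compute $S^\gamma_\omega$ correctly, and both are correct about the stationarity of
their subsets of $\gamma$.

Put $\kappa_1=j(\kappa)$, $\kappa_2=j(\kappa_1)$, and
\begin{align*}
 N_0&=V_\kappa\cap\HOD,\\
 N_1&=j(N_0)=V_{\kappa_1}\cap\HOD^{M_1},\\
 N_2&=j(N_1)=V_{\kappa_2}\cap\HOD^{M_2}.
\end{align*}
These are transitive models of ZFC, and $j\restricted N_1\colon N_1\to N_2$ is
elementary. By \L o\'s's theorem, $\lambda$ is an inaccessible cardinal of $N_1$.

\begin{claim}\label{Agree}
$N_1$ is a rank initial segment of $N_2$.
\end{claim}
\begin{proof}
Since $N_0\subseteq V_\kappa$, we have $N_1\cap V_\kappa=N_0$. Applying $j$ to this
equation gives $N_2\cap V_{\kappa_1}=N_1$.
\end{proof}

\begin{claim}\label{Images}
For each $\mu<\lambda$, $j''\mu\in N_2$.
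\end{claim}
\begin{proof}
Alternative (2) fails, so \L o\'s's theorem gives $\rho<\lambda$ and
$\vec S\in\HOD^{M_1}$ such that, in $M_1$, $\cf\rho>\omega$ and $\vec S$ is a
$\mu$-sequence of pairwise disjoint stationary subsets of $S^\rho_\omega$. As
$\rho<\kappa^+$, the same is true in $V$. Clearly $\vec S\in N_1$.

The embedding $j$ is continuous at ordinals of countable cofinality. Let
$\gamma=\sup j''\rho$ and $\vec T=j(\vec S)$. By Claim~\ref{Range},
\[
 j''\mu=\setof{\iota<j(\mu)}{T_\iota\cap S^\gamma_\omega
 \text{ is stationary in }\gamma}.
\]
Since $\omega<\cf\gamma\leq\kappa$, the right hand side is the same when computed in
$M_2$. There it is defined from ordinals and from $\vec T\in\HOD^{M_2}$. So
$j''\mu\in\HOD^{M_2}$. It is a subset of $j(\mu)<\kappa_2$, hence it is in $N_2$.
\end{proof}

Thus Claim~\ref{Derived} applies to $j\restricted N_1$ with $\nu=\lambda$. Let
$\vec U=\ordof{U_\rho}{\kappa\leq\rho<\lambda}$ be the resulting sequence. Each proper
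initial segment of $\vec U$ is in $N_1$, since it is obtained by projecting a single
$U_\rho$. The whole sequence need not be in $N_1$, so we change the model.

\begin{claim}\label{Condense}
There is an inner model $K$ of ZFC such that $\vec U\in K$ and
$V_\lambda^K=V_\lambda^{N_1}$.
\end{claim}
\begin{proof}
Fix a bijection $F\colon\lambda\to V_\lambda^{N_1}$ in $N_1$. Let
\[
 B=\setof{(\xi,\zeta)}{F(\xi)\in F(\zeta)},\qquad
 D=\setof{F^{-1}(U_\rho)}{\kappa\leq\rho<\lambda},
\]
and let $K=L[B,D]$. The function $F$ is the transitive collapse of $(\lambda,B)$.
Hence $F\in K$ and $V_\lambda^{N_1}\subseteq K$. Since $U_\rho$ determines $\rho$,
we also have $\vec U\in K$.

Let $\eta<\lambda$. By the regularity of $\lambda$, the ordinals $\rho$ with
$F^{-1}(U_\rho)<\eta$ are bounded in $\lambda$. So $D\cap\eta$ is computed from $F$
and a proper initial segment of $\vec U$, and it is in $N_1$. Of course
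$B\cap(\eta\times\eta)$ is in $N_1$ too.

Now let $x\in K$ be a subset of some $\mu<\lambda$. In $V$, take an elementary
substructure $Y$ of a sufficiently large $L_\theta[B,D]$ such that
$\mu\cup\{x,B,D,\lambda\}\subseteq Y$, $|Y|<\lambda$, and $\eta=Y\cap\lambda$ is an
ordinal. The transitive collapse of $Y$ is
$L_\zeta[B\cap(\eta\times\eta),D\cap\eta]$ for some $\zeta<\lambda$. It contains $x$
and belongs to $N_1$. So every bounded subset of $\lambda$ in $K$ is in $N_1$.

For $\xi<\lambda$, the preimage of $V_\xi^{N_1}$ under $F$ is bounded in $\lambda$.
Hence every subset of $V_\xi^{N_1}$ in $K$ is in $N_1$. By induction on $\xi$ we get
$V_\lambda^K=V_\lambda^{N_1}$.
\end{proof}

Theorem~\ref{Dichotomy} is contained in the following.

\begin{corollary}\label{InnerModel}
In $K$, $\lambda$ is inaccessible and $\kappa$ is $\lto\lambda$-supercompact.
Moreover $V_\kappa^K=V_\kappa\cap\HOD$, and the witnessing embedding $i$ can be
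chosen so that $i(\kappa)>\lambda$ and, for each formula $\varphi$,
\[
 i(V_\kappa^K)\vDash\varphi(\kappa,\lambda)\iff
 \setof{\alpha<\kappa}{V_\kappa\cap\HOD\vDash\varphi(\alpha,\alpha^+)}\in U.
\]
\end{corollary}
\begin{proof}
The cardinal $\lambda$ is regular in $V$, and by Claim~\ref{Condense} it is a strong
limit in $K$ and $\vec U$ is a $(\kappa,\lambda)$-tower in $K$. Let $i$ be the
embedding given by Claim~\ref{Tower} in $K$. We have
$V_\kappa^K=N_1\cap V_\kappa=N_0$.

If $X\subseteq V_\kappa$ is in $\HOD$, then $X=j(X)\cap V_\kappa$ is in $N_1$, and so
in $K$. This applies to the function $f$ on $\kappa$ given by
$f(\alpha)=(\alpha^+)^V$. As $j(f)(\kappa)=\lambda$, Claim~\ref{Tower}(3) gives
$i(f)(\kappa)=\lambda$, so $i(\kappa)>\lambda$. It also applies to
$X=\setof{\alpha<\kappa}{N_0\vDash\varphi(\alpha,f(\alpha))}$. Finally,
$\kappa\in i(X)$ iff $X\in U_\kappa$ iff $\kappa\in j(X)$.
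\end{proof}

\begin{corollary}\label{Correct}
Suppose $\HOD$ is $\omega$-correct, $U$ is a normal measure on $\kappa$, and
$\alpha^+$ is inaccessible in $\HOD$ for $U$-almost all $\alpha$. Then there is an
inner model $K$ as in Corollary~\ref{InnerModel}, with $\lambda=\kappa^+$.
\end{corollary}
\begin{proof}
If $\alpha^+$ is inaccessible in $\HOD$, it is a limit of regular cardinals of
$\HOD$. By Claim~\ref{Split}, alternative (2) of Theorem~\ref{Dichotomy} fails.
\end{proof}

For Theorem~\ref{Subtle} we use the following standard form of subtlety \cite{B}.
If $\kappa$ is subtle and $A_\alpha\subseteq\alpha$ for each inaccessible
$\alpha<\kappa$, then above any given ordinal below $\kappa$ there are inaccessible
$\alpha<\alpha'<\kappa$ with $A_\alpha=A_{\alpha'}\cap\alpha$.

\begin{proof}[Proof of Theorem~\ref{Subtle}]
For each inaccessible $\alpha<\kappa$ choose $\beta_\alpha\in(\alpha,\alpha^+)$ so that
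\[
 P_\alpha=V_{\beta_\alpha}\cap\HOD\prec V_{\alpha^+}\cap\HOD.
\]
Then $P_\alpha\vDash\mathrm{ZFC}$ and $|P_\alpha|=\alpha$. Choose a bijection
$e_\alpha\colon\alpha\to P_\alpha$ with $e_\alpha(1)=\alpha$ and
$e_\alpha(2\cdot\xi)=\xi$ for all $\xi<\alpha$. Let $A_\alpha\subseteq\alpha$ code, by
G\"odel pairing, the pullback along $e_\alpha$ of the elementary diagram of
$P_\alpha$.

Take $\alpha<\alpha'$, as large as we like, with $A_\alpha=A_{\alpha'}\cap\alpha$. Then
$\pi=e_{\alpha'}\circ e_\alpha^{-1}\colon P_\alpha\to P_{\alpha'}$ is elementary, its
critical point is $\alpha$, and $\pi(\alpha)=\alpha'>\beta_\alpha$. By
$\omega$-correctness, each $\xi<\beta_\alpha$ of countable cofinality has a cofinal
$\omega$-sequence in $P_\alpha$. So $\pi$ is continuous at all such $\xi$.

Let $\rho\in(\alpha,\beta_\alpha)$ be regular in $\HOD$. The sequence given by
Claim~\ref{Split} is in $P_\alpha$, and its image under $\pi$ is in $\HOD$. By
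Claim~\ref{Range}, $\pi''\rho$ is ordinal definable, hence it is in $P_{\alpha'}$.
Such $\rho$ are cofinal in $\beta_\alpha$, so Claim~\ref{Derived} applies with
$\nu=\beta_\alpha$. It shows that $\alpha$ is supercompact in $P_\alpha$. By
elementarity $\alpha$ is supercompact in $V_{\alpha^+}\cap\HOD$.
\end{proof}

\section{The upper bound}\label{sec:Upper}

Throughout this section $\lambda>\kappa$ is inaccessible and $j\colon V\to M$
witnesses that $\kappa$ is $\lto\lambda$-supercompact. We are also given
$f\colon\kappa\to\kappa$ such that each $f(\alpha)$ is an inaccessible above $\alpha$
and $j(f)(\kappa)=\lambda$. We write $f(\kappa)=\lambda$ when convenient.

First we prepare the ground model. Let $\vec U$ be the $(\kappa,\lambda)$-tower
derived from $j$, and let $A\subseteq\lambda$ code $V_\lambda$ and $\vec U$. Pass to
$L[A]$, and cut it at the first inaccessible above $\lambda$ if there is one. The GCH
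holds there from $\lambda$ on. By an Easton product of Cohen forcings arrange that,
for $\xi<\lambda$, the GCH fails at $\lambda^{+\xi+1}$ iff $\xi\in A$. This preserves
cardinals and adds no $\lambda$-sequences of ordinals.

Call the resulting model $V$. It has the same $V_\lambda$ as before and contains
$\vec U$. By Claim~\ref{Tower}, the limit embedding of $\vec U$ in this model, which
we again call $j\colon V\to M$, has all the properties listed above. It also gives the
same normal measure on $\kappa$. We have gained that every countable sequence of
ordinals is in $L[A]$, and that $A$ is ordinal definable in every extension of $V$ by
a forcing of size at most $\lambda$.

Define $S\subseteq\kappa$ by recursion: $\alpha\in S$ iff $\alpha$ is inaccessible
and $f(\beta)<\alpha$ for all $\beta\in S\cap\alpha$. Note that $\kappa\in j(S)$.
Let $P_{\kappa+1}$ be the backward Easton iteration which forces with
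$\Col(\alpha,\lto f(\alpha))$ at each $\alpha\in S\cup\{\kappa\}$ and is trivial
elsewhere. Let $G*g$ be generic, where $G\subseteq P_\kappa$ and
$g\subseteq\Col(\kappa,\lto\lambda)$, and put $W=V[G][g]$.

The following facts are standard. The iteration is countably closed and
$\lambda$-c.c., and has size $\lambda$. Each $\alpha\in S\cup\{\kappa\}$ is
inaccessible in $W$, and $(\alpha^+)^W=(2^\alpha)^W=f(\alpha)$. By \cite{DF}, the
iteration and its tails are cone homogeneous.

\begin{claim}\label{HODofW}
In $W$, every countable sequence of ordinals is in $\HOD$, and the sets of $\HOD$ of
rank below $\kappa$ are those of $V$. For $\alpha\in S\cup\{\kappa\}$ and
$x\subseteq\alpha$, the cardinal $\alpha^+$ is inaccessible in $\HOD_{\{x\}}$.
\end{claim}
\begin{proof}
The coding and the homogeneity give $L[A]\subseteq\HOD^W\subseteq V$. Since the
iteration adds no countable sequences, the first sentence follows.

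Let $G_\alpha*g_\alpha$ be the generic up to and including stage $\alpha$. Then
$x\in V[G_\alpha][g_\alpha]$. In that model the rest of the iteration is
homogeneous, and it is ordinal definable because $A$ is. So
$\HOD_{\{x\}}^W\subseteq\HOD_{\{x\}}^{V[G_\alpha][g_\alpha]}$.

By the chain condition $x\in V'=V[G_\alpha][g_\alpha\restricted\beta]$ for some
$\beta<f(\alpha)$. The remainder of the Levy collapse is homogeneous over $V'$, so
$\HOD_{\{x\}}^W\subseteq V'$. As $V'$ is an extension of $V$ by a forcing of size
less than $f(\alpha)$, the cardinal $f(\alpha)$ is inaccessible in $V'$.
\end{proof}

\begin{claim}\label{Measurable}
In $W$ there is a normal measure $U$ on $\kappa$ which contains every
$X\in\Pset(\kappa)^V$ with $\kappa\in j(X)$.
\end{claim}
\begin{proof}
Since $\kappa\in j(S)$, $j(f)(\kappa)=\lambda$ and $V_\lambda\subseteq M$, we have
\[
 j(P_\kappa)\simeq P_\kappa*\Col(\kappa,\lto\lambda)*\dot R.
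\]
By the $\lambda$-c.c., $M[G][g]$ is closed under sequences of length less than
$\lambda$ in $W$. So $R$, which is $\lambda$-closed in $M[G][g]$, is $\lambda$-closed
in $W$.

We regard conditions in $\Col(\kappa,\lto\lambda)$ as partial functions on
$\lambda\times\kappa$. For $\beta<\lambda$ let $\dot Q_\beta$ be the $R$-name for
$\Col(j(\kappa),\lto j(\beta))$, and let
\[
 m_\beta=\setof{((j(\eta),\xi),j(\zeta))}
 {((\eta,\xi),\zeta)\in\textstyle\bigcup g,\ \eta<\beta}.
\]
By closure $m_\beta\in M[G][g]$, and it has size less than $\lambda$ there. Hence it
is forced to be a condition in $\dot Q_\beta$. If $\beta<\beta'$, then $m_\beta$ is
the restriction of $m_{\beta'}$ to $j(\beta)\times j(\kappa)$.

In $W$, enumerate $\Pset(\kappa)$ without repetitions as $\ordof{X_\xi}{\xi<\lambda}$.
Choose an increasing sequence $\ordof{\beta_\xi}{\xi<\lambda}$ in $(\kappa,\lambda)$
such that $X_\xi$ has a $P_\kappa*\Col(\kappa,\lto\beta_\xi)$-name $\dot X_\xi\in V$.
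We build a decreasing sequence of conditions $(r_\xi,\dot q_\xi)$ such that:
\begin{itemize}
\item $(r_\xi,\dot q_\xi)\in R*\dot Q_{\beta_\xi}$, and $r_\xi$ forces
$m_{\beta_\xi}\subseteq\dot q_\xi$;
\item over $M[G][g]$, $(r_\xi,\dot q_\xi)$ decides whether $\kappa\in j(\dot X_\xi)$.
\end{itemize}
At stage $\xi$ the sequence built so far is in $M[G][g]$. Let $r$ be a lower bound of
the $r_\eta$ for $\eta<\xi$, and let $\dot q$ name
$m_{\beta_\xi}\cup\bigcup_{\eta<\xi}\dot q_\eta$. The domain of $\dot q_\eta$ is
contained in $j(\beta_\eta)\times j(\kappa)$, where $m_{\beta_\xi}$ agrees with
$m_{\beta_\eta}$. So $r$ forces $\dot q\in\dot Q_{\beta_\xi}$. Extend $(r,\dot q)$ in
$R*\dot Q_{\beta_\xi}$ so as to decide the statement.

Let $U$ consist of those $X_\xi$ for which $(r_\xi,\dot q_\xi)$ forces
$\kappa\in j(\dot X_\xi)$. Then $U\in W$.

Fix $\xi<\lambda$, and let $H*h\subseteq R*\dot Q_{\beta_\xi}$ be generic over $W$ and
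contain $(r_\xi,\dot q_\xi)$. As $P_\kappa$ is a direct limit, $j$ lifts to
$V[G]\to M[G][g][H]$. This lift sends each $p\in g\restricted\beta_\xi$ to
$j''p\subseteq m_{\beta_\xi}$. So it lifts further to
\[
 j_\xi\colon V[G][g\restricted\beta_\xi]\to M[G][g][H][h],
\]
and for all $\eta\leq\xi$ we have $X_\eta\in U$ iff $\kappa\in j_\xi(X_\eta)$.

Given a $\kappa$-sequence of subsets of $\kappa$ in $W$, all large enough
$\xi<\lambda$ are such that the sequence is in $V[G][g\restricted\beta_\xi]$ and its
terms are among the $X_\eta$ with $\eta\leq\xi$. So on these sets $U$ agrees with the
measure derived from $j_\xi$. It follows that $U$ is a nonprincipal, $\kappa$-complete,
normal ultrafilter. Since each $j_\xi$ extends $j$, it contains the required sets of
$V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Equi}]
Clearly (2) implies (3), and by Corollary~\ref{Correct}, (3) gives an inner model of
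(1).

Assume (1), witnessed by $j$. Replace $\lambda$ by the least inaccessible above
$\kappa$, and let $f(\alpha)$ be the least inaccessible above $\alpha$. Since
$V_\lambda\subseteq M$, we have $j(f)(\kappa)=\lambda$. Construct $W$ as above. Each
inaccessible of the prepared ground model either is in $S\cup\{\kappa\}$ or equals
$f(\alpha)$ for some $\alpha$ in this set. So the inaccessibles of $W$ are exactly the
members of $S\cup\{\kappa\}$. By Claims~\ref{HODofW} and~\ref{Measurable}, $W$
satisfies (2).
\end{proof}

The same proof calibrates stronger demands on the successor cardinals. In the
following, $\varphi(\alpha,\beta)$ may for example say that $\beta$ is measurable.

\begin{corollary}\label{Scheme}
For each formula $\varphi$, the following are equiconsistent over ZFC.
\begin{enumerate}
\item There are an inaccessible $\lambda>\kappa$ and an embedding $j$ witnessing that
$\kappa$ is $\lto\lambda$-supercompact, such that $j(\kappa)>\lambda$ and
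$j(V_\kappa)\vDash\varphi(\kappa,\lambda)$.
\item Every countable sequence of ordinals is in $\HOD$, and there is a normal measure
on some $\kappa$ concentrating on the $\alpha$ such that $\alpha^+$ is inaccessible in
$\HOD$ and $V_\kappa\cap\HOD\vDash\varphi(\alpha,\alpha^+)$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Corollary~\ref{Correct}, (2) gives an inner model of (1).

Assume (1), and replace $\lambda$ by the least inaccessible above $\kappa$ with
$j(V_\kappa)\vDash\varphi(\kappa,\lambda)$. Let $f(\alpha)$ be the least inaccessible
$\beta\in(\alpha,\kappa)$ with $V_\kappa\vDash\varphi(\alpha,\beta)$, or the least
inaccessible above $\alpha$ if there is none. Then $j(f)(\kappa)=\lambda$. The measure
of Claim~\ref{Measurable} contains the ground model set
$\setof{\alpha\in S}{V_\kappa\vDash\varphi(\alpha,f(\alpha))}$. By
Claim~\ref{HODofW}, it witnesses (2) in $W$.
\end{proof}

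\end{document}
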